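\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Nl}{\mathcal N}
\newcommand{\Res}{\mathcal T}
\newcommand{\Ham}{\mathcal H}
\newcommand{\Far}{\mathcal F}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[The large-box limit of NLS]{The large-box limit of the nonlinear Schr\"odinger equation at arbitrary amplitude}
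\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-box limit of the defocusing nonlinear Schr\"odinger equation for localized data of arbitrary size, for all odd powers from the mass-critical to the energy-critical one. The solution is described by an ordered product of Euclidean scattering operators, with one factor for each rational revival time. Above the mass-critical power, the limiting evolution jumps on a dense set of times. At the mass-critical power, and whenever the coupling tends to zero, the product converges to the continuous resonant flow. This removes the smallness assumption from the theorems of Faou--Germain--Hani and Buckmaster--Germain--Hani--Shatah. For the cubic equation in two dimensions we treat all profiles in $L^2$ and compute the limit of the $L^4$ norm on the logarithmic time scale of Herr and Kwak.
\end{abstract}

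\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $\T^d_L=\R^d/(2\pi L\Z)^d$, $L\ge2$, and let $\Pi_L\phi(x)=\sum_{n\in\Z^d}\phi(x+2\pi Ln)$ be the periodization of a function $\phi$ on $\R^d$. We study the defocusing nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{eq:NLS}
\begin{split}
i\partial_tu+\De u&=\la F(u),\qquad F(u)=|u|^{2k}u,\\
u(0)&=\Pi_L\phi,
\end{split}
\end{equation}
on $\T_L^d$, for fixed $\phi$ and $L\to\infty$. The coupling $\la\in(0,1]$ may depend on $L$. Throughout, $d$ and $k$ are positive integers with
\begin{equation}\label{eq:range}
\ka:=dk\ge2,\qquad (d-2)k\le2 .
\end{equation}
The equation is mass-critical if $\ka=2$ and energy-critical if $(d-2)k=2$. After rescaling to the unit torus, \eqref{eq:NLS} with $\la=1$ describes a bubble of width $1/L$ and fixed critical norm.

On $\R^d$ the long-time behaviour is known \cite{GV85,Nak,CKSTT,RV,Dod1,Dod2}. For $0<\ep\le1$, every Schwartz solution of
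\begin{equation}\label{eq:Eucl}
i\partial_sU+\De U=\ep F(U)\quad\text{on }\R\times\R^d
\end{equation}
is global, and $e^{-is\De}U(s)$ converges in $\Sch(\R^d)$ as $s\to-\infty$ and as $s\to+\infty$. We call the limits the \emph{incoming} and the \emph{outgoing state}. The scattering operator $S_\ep:\Sch\to\Sch$ maps the former to the latter, see Lemma \ref{lem:scat}.

In a box, the outgoing wave wraps around and refocuses. The large-data theory on tori is based on time intervals so short that this has no effect. For the energy-critical problem this is the extinction lemma of Ionescu and Pausader \cite{IP}. For the cubic equation on $\T^2$ at frequency $N$, Herr and Kwak \cite{HK2} reduce the dynamics on intervals of length $o(1/\log N)$ to Dodson's theorem, and deduce global well-posedness in $H^s$, $s>0$. They also show, for Gaussian data of small mass with sparse Fourier support, that a nonlinear phase appears at times of order $1/\log N$.

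The effect of the refocusing has been identified in the weakly nonlinear regime. If $\la$ is smaller than a negative power of $L$, then the profile $e^{-it\De}u(t)$ follows the \emph{continuous resonant equation}
\begin{equation}\tag{CR}\label{eq:CR}
i\partial_\sigma h=\Res(h):=\int_\R e^{-is\De}F(e^{is\De}h)\,ds
\end{equation}
in a slow time $\sigma$. This was proved by Faou, Germain and Hani \cite{FGH} for the cubic equation in two dimensions, and by Buckmaster, Germain, Hani and Shatah \cite{BGHS} for other dimensions and powers. Here we find the effective dynamics for all $\la\in(0,1]$, with no restriction on the size of $\phi$.

Let $\Far_L$ be the set of reduced fractions $r=a/q\ge0$ with $q\le L$. For $r\in\Far_L$ put
\[
t_r=\pi L^2r,\qquad \ep_r=\la q^{-\ka}.
\]
The Farey dissection, scaled by $\pi L^2$, partitions $[0,\infty)$ into intervals $I_r\ni t_r$. We attach a Euclidean solution $U_r$ to each $r\in\Far_L$:
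\begin{itemize}
\item $U_0$ solves \eqref{eq:Eucl} with $\ep=\la$ and $U_0(0)=\phi$. Its outgoing state is denoted by $\phi_+$.
\item For $r>0$, $U_r$ solves \eqref{eq:Eucl} with $\ep=\ep_r$. Its incoming state is the outgoing state of the solution attached to the preceding fraction.
\end{itemize}
With Euler's function $\varphi$, the relevant time scale is
\[
t_*=\frac{\pi L^2}{\la\La_L},\qquad
\La_L=\sum_{q\le L}\frac{\varphi(q)}{q^\ka}=
\begin{cases}
\frac{6}{\pi^2}\log L+O(1),&\ka=2,\\[2pt]
\frac{\zeta(\ka-1)}{\zeta(\ka)}+o(1),&\ka\ge3.
\end{cases}
\]

\begin{thm}[Large-box dynamics]\label{thm:main}
Let $\phi\in\Sch(\R^d)$ and $T>0$. There exist $L_0$ and $C$ such that for all $L\ge L_0$ and $\la\in(0,1]$, \eqref{eq:NLS} has a smooth solution $u$ on $[0,Tt_*]$, and
\begin{equation}\label{eq:main}
\norm{u(t)-e^{it_r\De}\Pi_LU_r(t-t_r)}_{L^2(\T^d_L)}\le C\,\frac{L^{2-\ka}}{\La_L}
\end{equation}
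for all $r\in\Far_L$ and $t\in I_r\cap[0,Tt_*]$. As $L\to\infty$, the difference also tends to zero in every $H^m(\T_L^d)$, uniformly in $t$ and $\la$.
\end{thm}

The approximation in \eqref{eq:main} consists of $q^d$ translates of $q^{-d/2}U_r$, each multiplied by a unimodular constant (Lemma \ref{lem:Talbot}). Each of them solves \eqref{eq:Eucl} with the original coupling $\la$. Thus the wave splits into $q^d$ bubbles near $t_r$, and every bubble scatters as it would in the whole space.

If $\ka\ge3$ and the coupling is fixed, then no averaging takes place.

\begin{thm}[Limit in the mass-supercritical case]\label{thm:jump}
Let $\ka\ge3$, $\la=1$ and $\phi\in\Sch(\R^d)$. For $Q\ge1$ and $\tau\ge0$, let $G_Q(\tau)$ be obtained from $\phi_+$ by applying $S_{q^{-\ka}}$ for all reduced fractions $a/q\in(0,\tau]$ with $q\le Q$, in increasing order of $a/q$. Then $G_Q(\tau)$ converges in $\Sch(\R^d)$ as $Q\to\infty$, locally uniformly in $\tau$. The limit $G$ satisfies
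\begin{equation}\label{eq:jump}
G(r)=S_{q^{-\ka}}G(r-)\quad\text{for every reduced fraction }r=a/q>0,
\end{equation}
and for every irrational $\tau>0$,
\begin{equation}\label{eq:irr}
\lim_{L\to\infty}\norm{u(\pi L^2\tau)-e^{i\pi L^2\tau\De}\Pi_LG(\tau)}_{L^2(\T^d_L)}=0 .
\end{equation}
If $\phi\ne0$, then $\norm{G(r)-G(r-)}_{L^2}\sim q^{-\ka}$ for all $r=a/q$ in a given bounded interval with $q$ sufficiently large.
\end{thm}

This covers, for instance, the cubic equation in three dimensions. In particular, \eqref{eq:CR} does not describe such solutions. It is recovered as soon as $\la/\La_L\to0$.

\begin{thm}[Continuous resonant limit]\label{thm:CR}
In the setting of Theorem \ref{thm:main}, let $h$ be the global solution of \eqref{eq:CR} with $h(0)=\phi_+$. Then, for $0\le t\le Tt_*$,
\begin{equation}\label{eq:CRbound}
\norm{u(t)-e^{it\De}\Pi_Lh(t/t_*)}_{L^2(\T_L^d)}\le C\Big(\sqrt{\frac{\la}{\La_L}}+\frac{L^{2-\ka}}{\La_L}+\la\jp t^{1-\ka}\Big).
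\end{equation}
\end{thm}

For $\ka\ge3$, this gives \eqref{eq:CR} whenever $\la\to0$, however slowly. For $\ka=2$ there is no condition on $\la$ at all. The initial value is the outgoing state $\phi_+$, which agrees with $\phi$ only in the limit $\la\to0$.

In the setting of \cite{FGH,HK2}, the result extends to the critical space. Let $Q_L=[-\pi L,\pi L]^d$.

\begin{thm}[The cubic equation in two dimensions]\label{thm:L2}
Let $d=2$, $k=1$, $\la=1$ and $\phi\in L^2(\R^2)$. Let $U$ be the Euclidean solution with $U(0)=\phi$, let $\phi_+$ be its outgoing state, and let $h\in C(\R;L^2)$ solve \eqref{eq:CR} with $h(0)=\phi_+$. Let $u_L$ be solutions of the equation in \eqref{eq:NLS} such that
\[
\norm{u_L(0)-\phi}_{L^2(Q_L)}\to0,\qquad \norm{u_L(0)}_{H^1(\T_L^2)}\le L^A
\]
for some fixed $A>0$. Then, for every $T>0$ and any numbers $b_L\to\infty$,
\begin{equation}\label{eq:L2conv}
\sup_{b_L\le t\le Tt_*}\norm{e^{-it\De}u_L(t)-h(t/t_*)}_{L^2(Q_L)}\to0
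\end{equation}
and
\begin{equation}\label{eq:L4conv}
\norm{u_L}_{L^4([0,Tt_*]\times\T_L^2)}^4\to\norm U_{L^4([0,\infty)\times\R^2)}^4+T\norm{e^{is\De}\phi_+}_{L^4(\R\times\R^2)}^4 .
\end{equation}
\end{thm}

On the unit torus, $[0,Tt_*]$ becomes an interval of length comparable to $T/\log L$. Herr and Kwak \cite{HK2} bound the $L^4$ norm on such intervals, and \eqref{eq:L4conv} evaluates it, at every mass. Theorem \ref{thm:CR} also contains the defocusing case of the $L^2$ approximation in \cite[Theorem 1.5]{HK2}, without the smallness of the mass, see Remark \ref{rem:three}.

Several ideas come from earlier work. The splitting of a linear wave at rational times is the Talbot effect \cite{BK}, which also underlies Bourgain's kernel estimate \cite[Lemma 3.18]{Bou}. Nonlinear versions in one dimension were studied in \cite{ET,BV}. Carles \cite{Car} described successive focus crossings in a harmonic trap by iterating the scattering operator. Our weighted estimates use a finite-difference version of the Galilean vector field of Ginibre and Velo \cite{GV79}. The new point is to follow a large solution through all revivals at once. Their number is unbounded and their times become dense.

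The results have two limitations. They concern data generated by one Euclidean profile, and do not extend the well-posedness theory for general periodic data. In particular, we do not obtain a periodic counterpart of the theorem of Su and Zhao \cite{SZ} for the cubic equation in $H^s(\R^3)$, $s>1/2$. Also, for $\ka=2$ and $\la=1$, they stop a factor $\log L$ short of the revival time $\pi L^2$.

\subsection*{Organisation of the paper}
Section \ref{sec:pre} collects the weighted norms, the Farey dissection and the Euclidean theory. Section \ref{sec:rev} contains the estimates near a revival. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Theorems \ref{thm:jump} and \ref{thm:CR} in Section \ref{sec:lim}, and Theorem \ref{thm:L2} in Section \ref{sec:L2}.

\subsection*{Logical structure}
We treat the equation for the profile $e^{-it\De}u(t)$ as an ordinary differential equation in a weighted Sobolev space. Galilean invariance shows that its coefficient is integrable over $[0,Tt_*]$, uniformly in $L$ and $\la$ (Lemmas \ref{lem:count} and \ref{lem:tame}). On each $I_r$ the vector field agrees with a Euclidean one up to $O(\la L^{-\ka})$ (Lemma \ref{lem:cons}). Theorem \ref{thm:main} follows from these facts and the Euclidean scattering theorems. Theorems \ref{thm:jump} and \ref{thm:CR} then identify the limit of the product of scattering operators. A periodic Strichartz estimate, that of \cite{HK1}, is needed only for Theorem \ref{thm:L2}.

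\section{Preliminaries}\label{sec:pre}

We write $\jp x=(1+|x|^2)^{1/2}$, and $(\cdot,\cdot)$ for the $L^2$ inner product. The notation $A\les B$ means $A\le CB$, and $A\sim B$ means $A\les B\les A$. Constants may depend on $d$, $k$ and on regularity indices, but never on $L$, $\la$, $\ep$, $r$ or time. For an integer $m\ge0$ we put
\[
m'=\lfloor m/2\rfloor+2d+1,\qquad m_*=4d+4 .
\]
Note that $m'\le m-1$ if $m\ge m_*$.

\subsection*{Weighted norms}
Let $\Sigma^m$ be the space of functions on $\R^d$ with finite norm
\[
\norm\psi_m^2=\sum_{|\alpha|+|\beta|\le m}\norm{x^\alpha\partial^\beta\psi}_{L^2}^2 .
\]
We recall that $\norm\psi_m$ is comparable to $\norm{(|x|^2-\De)^{m/2}\psi}_{L^2}$ and to $\sum_{|\alpha|\le m}(\norm{\partial^\alpha\psi}_{L^2}+\norm{x^\alpha\psi}_{L^2})$. On $\T_L^d$, put $e_j=e^{ix_j/L}$, $X_j=L(e_j-1)$ and
\[
\norm f_{m,L}^2=\sum_{|\alpha|+|\beta|\le m}\norm{X^\alpha\partial^\beta f}_{L^2(\T_L^d)}^2 .
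\]
We have $|X_j|\le|x_j|$ everywhere, and $|X_j|\sim|x_j|$ for $|x_j|\le3\pi L/2$. Fix $\chi\in C_c^\infty((-3\pi/2,3\pi/2)^d)$ with $\sum_n\chi(\cdot+2\pi n)=1$, and let $Ef(x)=\chi(x/L)f(x)$. Then
\begin{equation}\label{eq:ext}
\Pi_LEf=f,\qquad\norm{Ef}_m\sim\norm f_{m,L}.
\end{equation}
Interpolation in the scale $\Sigma^m$ therefore gives
\begin{equation}\label{eq:interp}
\norm f_{n,L}\les\norm f_{L^2}^{1-n/m}\norm f_{m,L}^{n/m},\qquad0\le n\le m .
\end{equation}
Summing over the translates of $Q_L$ with the Cauchy--Schwarz inequality, we also obtain
\begin{equation}\label{eq:per}
\norm{\Pi_L\psi}_{m,L}\les\norm\psi_{m+d},\qquad
\norm{\Pi_L\psi-\psi}_{L^2(Q_L)}+\norm\psi_{L^2(\R^d\setminus Q_L)}\les L^{-1}\norm\psi_{d+1}.
\end{equation}

\subsection*{The Farey dissection}
Consecutive elements $a/q<\tilde a/\tilde q$ of $\Far_L$ satisfy $\tilde aq-a\tilde q=1$ and $L<q+\tilde q\le2L$, see \cite[Chapter III]{HW}. The common endpoint of the corresponding intervals is, by definition, $\pi L^2(a+\tilde a)/(q+\tilde q)$. Apart from the left endpoint $0$ of $I_0$, each endpoint $t$ of $I_r$ thus satisfies
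\begin{equation}\label{eq:arc}
\frac{\pi L}{2q}\le|t-t_r|\le\frac{\pi L}{q}.
\end{equation}
For $t\in I_r$ we write $s=t-t_r$ and
\begin{equation}\label{eq:omega}
\omega(t)=(q\jp s)^{-d/2}.\quad\text{By \eqref{eq:arc},}\quad q\jp s\le5L .
\end{equation}
Given $T>0$, let $\Far_L^T$ be the set of $r\in\Far_L$ for which $I_r$ meets $[0,Tt_*]$.

\begin{lem}\label{lem:count}
Every $r\in\Far_L^T$ satisfies $r\le2T/(\la\La_L)$, and
\begin{equation}\label{eq:count}
\sum_{r\in\Far_L^T}\ep_r+\la\int_0^{Tt_*}\omega(t)^{2k}\,dt\les1+T .
\end{equation}
\end{lem}
\begin{proof}
Let $\tau_*=T/(\la\La_L)$. If $0<r\in\Far_L^T$, then $r\le\tau_*+1/(qL)\le\tau_*+r/2$, because $r\ge1/q$. At most $2q\tau_*$ fractions in $(0,2\tau_*]$ have denominator $q$. Hence the sum is at most $\la+2\la\tau_*\sum_{q\le L}q^{1-\ka}\les1+T$. Since $\ka\ge2$, we have $\la\int_{I_r}\omega^{2k}\les\ep_r$.
\end{proof}

\subsection*{The Euclidean problem}
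Define
\begin{equation}\label{eq:N}
\Nl_s(\psi_1,\dots,\psi_{2k+1})=e^{-is\De}\big(V_1\overline{V_2}V_3\cdots\overline{V_{2k}}V_{2k+1}\big),\qquad V_l=e^{is\De}\psi_l,
\end{equation}
and $\Nl_s(\psi)=\Nl_s(\psi,\dots,\psi)$. Then $U$ solves \eqref{eq:Eucl} if and only if its profile $g(s)=e^{-is\De}U(s)$ solves $i\partial_sg=\ep\Nl_s(g)$. The identity $e^{is\De}(e^{i\xi\cdot x}\psi)(x)=e^{i\xi\cdot x-is|\xi|^2}(e^{is\De}\psi)(x-2s\xi)$ gives
\begin{equation}\label{eq:boost}
e^{i\xi\cdot x}\Nl_s(\psi_1,\dots,\psi_{2k+1})=\Nl_s(e^{i\xi\cdot x}\psi_1,\dots,e^{i\xi\cdot x}\psi_{2k+1}).
\end{equation}

\begin{lem}\label{lem:decay}
For all integers $n,m\ge0$ and $s\in\R$,
\begin{align}
|e^{is\De}\psi(x)|&\les\jp s^{-d/2}\jp{x/\jp s}^{-n}\norm\psi_{n+d},\label{eq:pt}\\
\norm{\Nl_s(\psi_1,\dots,\psi_{2k+1})}_m&\les\jp s^{-\ka}\sum_l\norm{\psi_l}_m\prod_{j\ne l}\norm{\psi_j}_{m'}.\label{eq:multi}
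\end{align}
\end{lem}
\begin{proof}
Sobolev embedding gives $\norm{\jp x^n\psi}_{L^\infty}\les\norm\psi_{n+d}$. For $|s|\le1$, the group $e^{is\De}$ is uniformly bounded on $\Sigma^{n+d}$. For $|s|\ge1$ we use
\[
|e^{is\De}\psi(x)|=(4\pi|s|)^{-d/2}\Big|\int e^{-ix\cdot y/(2s)}e^{i|y|^2/(4s)}\psi(y)\,dy\Big|
\]
and the uniform boundedness on $\Sigma^{n+d}$ of the Fourier transform and of multiplication by $e^{i|y|^2/(4s)}$. This proves \eqref{eq:pt}.

Differentiating \eqref{eq:boost} at $\xi=0$ shows that, up to signs, multiplication by $x_j$ acts on $\Nl_s$ by the Leibniz rule, as $\partial_j$ does. When $x^\alpha\partial^\beta$ is distributed in this way, at most one factor receives order greater than $m/2$. We estimate a factor of highest order in $L^2$, and the other $2k$ factors in $L^\infty$ by \eqref{eq:pt}.
\end{proof}

The following is the large-data scattering theorem, combined with the standard small-data bound.

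\begin{prop}[\cite{GV85,Nak,CKSTT,RV,Dod1,Dod2}, see also \cite{PV,Tao}]\label{prop:known}
Assume \eqref{eq:range} and let $B>0$. If $\norm{V(0)}_{H^1(\R^d)}\le B$, then the solution of $i\partial_sV+\De V=F(V)$ is global, and $\norm V_{L^{k(d+2)}(\R\times\R^d)}\les_B\norm{V(0)}_{H^1}$.
\end{prop}

\begin{lem}\label{lem:scat}
Let $0<\ep\le1$, $s_0\in\{-\infty,0\}$ and $\psi\in\Sch$ with $\norm\psi_{H^1}\le B$. There is a unique solution $g\in C([-\infty,\infty];\Sch)$ of $i\partial_sg=\ep\Nl_s(g)$ with $g(s_0)=\psi$. For every $m\ge m_*$,
\begin{equation}\label{eq:persist}
\sup_s\norm{g(s)-\psi}_m\les_B\ep\norm\psi_m .
\end{equation}
If $s_0=-\infty$, then $S_\ep\psi:=g(+\infty)$ has the same $L^2$ norm and the same $H^1$ norm as $\psi$. Moreover, if $\psi$ and $\tilde\psi$ lie in a bounded subset of $\Sigma^m$, then, with $C$ depending on this set,
\begin{align}
\norm{g(s)-g(\pm\infty)}_m&\le C\ep\jp s^{1-\ka}\qquad(\pm s\ge0),\label{eq:tail}\\
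\norm{S_\ep\psi-S_\ep\tilde\psi}_m&\le e^{C\ep}\norm{\psi-\tilde\psi}_m,\label{eq:lip}\\
\norm{S_\ep\psi-\psi+i\ep\Res(\psi)}_m&\le C\ep^2 .\label{eq:born}
\end{align}
\end{lem}
\begin{proof}
The factor $\jp s^{-\ka}$ in \eqref{eq:multi} is integrable. So there is a unique solution near $s_0$ in $\Sigma^{m_*}$, which continues as long as this norm stays bounded. By \eqref{eq:multi} and induction on $m$, it takes values in $\Sch$. The function $U=e^{is\De}g$ conserves the mass and the energy $\norm{\nabla U}_{L^2}^2+\frac\ep{k+1}\norm U_{L^{2k+2}}^{2k+2}$. If $s_0=-\infty$, then these equal $\norm\psi_{L^2}^2$ and $\norm{\nabla\psi}_{L^2}^2$, by \eqref{eq:pt}. In both cases $\norm{U(s)}_{H^1}\les_B1$. Proposition \ref{prop:known}, applied to $\ep^{1/(2k)}U$, yields $\norm U_{L^\rho_{s,x}}\les_B1$ with $\rho=k(d+2)$.

Let $p=2(d+2)/d$, and let $Z$ stand for $\nabla$ or for
\[
e^{is\De}xe^{-is\De}=x+2is\nabla=2is\,e^{i|x|^2/(4s)}\nabla e^{-i|x|^2/(4s)}.
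\]
Both operators commute with $i\partial_s+\De$. Since $1/p'=1/p+2k/\rho$, the H\"older and Gagliardo--Nirenberg inequalities, applied to $U$ or to $e^{-i|x|^2/(4s)}U$, give
\[
\norm{Z^\alpha F(U)}_{L^{p'}_{s,x}}\les\norm U_{L^\rho_{s,x}}^{2k}\sum_{|\beta|=|\alpha|}\norm{Z^\beta U}_{L^p_{s,x}}
\]
on every time interval. We divide the lifespan into $O_B(1)$ intervals on which $\norm U_{L^\rho_{s,x}}$ is small. The Strichartz estimates on these intervals give $\norm{Z^\alpha U}_{L^p_{s,x}}\les_B\norm\psi_m$ for $|\alpha|\le m$. Applying the dual Strichartz estimate to the Duhamel integral proves \eqref{eq:persist}.

Hence $g$ is global and, by \eqref{eq:multi}, converges at $\pm\infty$ at the rate \eqref{eq:tail}. Evaluating the mass and the energy at $+\infty$ shows that $S_\ep$ preserves the two norms. Finally, \eqref{eq:lip} follows from \eqref{eq:multi} and Gronwall's inequality, and \eqref{eq:born} follows by inserting \eqref{eq:persist} into the Duhamel formula.
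\end{proof}

By \eqref{eq:multi}, $\Res$ is Lipschitz on bounded subsets of $\Sigma^m$, $m\ge m_*$. Letting $\ep\to0$ in Lemma \ref{lem:scat}, we see that \eqref{eq:CR} conserves the $L^2$ and $H^1$ norms, and that $\norm{\Res(\psi)}_m\les_B\norm\psi_m$. Thus Schwartz solutions of \eqref{eq:CR} are global, and their norms grow at most exponentially. The flow also conserves
\[
\Ham(\psi)=(\Res(\psi),\psi)=\norm{e^{is\De}\psi}_{L^{2k+2}(\R\times\R^d)}^{2k+2},
\]
because the derivative of $\Ham$ at $\psi$ is $(2k+2)\operatorname{Re}(\Res(\psi),\cdot)$.

\section{Estimates near a revival}\label{sec:rev}

We begin with the Talbot identity \cite{BK} and include its short proof.

\begin{lem}\label{lem:Talbot}
Let $r=a/q$ be reduced. There exist a translate $\Gamma$ of $\frac{2\pi L}q\Z^d$ and numbers $c_y$, $y\in\Gamma$, with $|c_y|=q^{-d/2}$, such that
\begin{equation}\label{eq:Talbot}
e^{it_r\De}\Pi_L\psi=\sum_{y\in\Gamma}c_y\,\psi(\cdot-y)
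\end{equation}
for all $\psi\in\Sch(\R^d)$.
\end{lem}
\begin{proof}
The multiplier of $e^{it_r\De}$ at frequency $n/L$ is $e^{-i\pi a|n|^2/q}$. It factors over the coordinates, so we may assume $d=1$. Choose $\nu\in\{0,1\}$ with $\nu\equiv aq\pmod2$. Then
\[
\theta_b(n)=e^{-i\pi an^2/q+i\pi n(2b+\nu)/q}
\]
is $q$-periodic in $n$, and Fourier inversion on $\Z/q\Z$ gives
\[
e^{-i\pi an^2/q}=\sum_{b=0}^{q-1}\gamma_b\,e^{-i\pi n(2b+\nu)/q},\qquad\gamma_b=\frac1q\sum_{n=0}^{q-1}\theta_b(n).
\]
Since $a$ and $q$ are coprime,
\[
q^2|\gamma_b|^2=\sum_{j=0}^{q-1}\theta_b(j)\sum_{n=0}^{q-1}e^{-2\pi iajn/q}=q .
\]
The multiplier $e^{-i\pi n(2b+\nu)/q}$ is the translation by $\pi L(2b+\nu)/q$. Expanding $\Pi_L$ yields \eqref{eq:Talbot}.
\end{proof}

Let $\Nl^L_t$ be defined as in \eqref{eq:N}, with the free evolution on $\T_L^d$.

\begin{lem}\label{lem:tame}
For $t\ge0$, $m\ge0$ and smooth $f,\tilde f$ on $\T_L^d$,
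\begin{align}
\norm{e^{it\De}f}_{L^\infty}&\les\omega(t)\norm f_{2d+1,L},\label{eq:sup}\\
\norm{\Nl^L_t(f)}_{m,L}&\les\omega(t)^{2k}\norm f_{m',L}^{2k}\norm f_{m,L},\label{eq:tame}\\
\norm{\Nl^L_t(f)-\Nl^L_t(\tilde f)}_{L^2}&\les\omega(t)^{2k}\big(\norm f_{2d+1,L}+\norm{\tilde f}_{2d+1,L}\big)^{2k}\norm{f-\tilde f}_{L^2}.\label{eq:diff}
\end{align}
\end{lem}
\begin{proof}
Let $t=t_r+s\in I_r$. By \eqref{eq:ext}, $e^{it\De}f=e^{it_r\De}\Pi_Le^{is\De}Ef$. Hence \eqref{eq:Talbot} and \eqref{eq:pt} give
\[
|e^{it\De}f(x)|\les\omega(t)\norm{Ef}_{2d+1}\sum_{y\in\Gamma}\jp{(x-y)/\jp s}^{-d-1}.
\]
By \eqref{eq:omega}, the spacing $2\pi L/q$ of $\Gamma$ is at least $\jp s$, so the sum is bounded. This proves \eqref{eq:sup}, and \eqref{eq:diff} follows.

The identity \eqref{eq:boost} holds on $\T_L^d$ for $\xi\in L^{-1}\Z^d$. Telescoping it gives the discrete Leibniz rule
\[
X_j\Nl_t^L(f_1,\dots,f_{2k+1})=\sum_{l=1}^{2k+1}\Nl_t^L(e_jf_1,\dots,e_jf_{l-1},X_jf_l,f_{l+1},\dots,f_{2k+1}).
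\]
For $|\alpha|+|\beta|\le m$, the function $X^\alpha\partial^\beta\Nl_t^L(f)$ is therefore a sum of $O(1)$ terms $\Nl_t^L(f_1,\dots,f_{2k+1})$ with
\[
f_l=e^{i\gamma_l\cdot x/L}X^{\alpha_l}\partial^{\beta_l}f,\qquad\sum_l\alpha_l=\alpha,\quad\sum_l\beta_l=\beta,\quad\gamma_l\in\Z^d,\quad|\gamma_l|\le m .
\]
A factor of highest order satisfies $\norm{f_l}_{L^2}\le\norm f_{m,L}$. The others have order at most $m/2$. Since all derivatives of $e_j$ and $X_j$ of positive order are uniformly bounded, these satisfy $\norm{f_l}_{2d+1,L}\les\norm f_{m',L}$. Now \eqref{eq:sup} implies \eqref{eq:tame}.
\end{proof}

The next lemma shows that different bubbles hardly interact.

\begin{lem}\label{lem:cons}
For $r=a/q\in\Far_L$, $t=t_r+s\in I_r$ and $\psi\in\Sch(\R^d)$,
\begin{equation}\label{eq:cons}
\norm{\Nl_t^L(\Pi_L\psi)-q^{-\ka}\Pi_L\Nl_s(\psi)}_{L^2(\T_L^d)}\les L^{-\ka}\norm\psi_{\ka+2d}^{2k+1}.
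\end{equation}
\end{lem}
\begin{proof}
By homogeneity we assume $\norm\psi_{\ka+2d}=1$. Let $V=e^{is\De}\psi$ and $v_y=c_yV(\cdot-y)$. Then $F(v_y)=q^{-\ka}c_yF(V)(\cdot-y)$. Applying \eqref{eq:Talbot} to $V$ and to $F(V)$, we find that $e^{it\De}$ maps the function in \eqref{eq:cons} to
\[
D=F\Big(\sum_{y\in\Gamma}v_y\Big)-\sum_{y\in\Gamma}F(v_y).
\]
Put $n=\ka+d$ and $\vartheta=q\jp s/L\le5$, so that $\omega=\omega(t)=(L\vartheta)^{-d/2}$. Given $x$, let $y_0$ be a nearest point of $\Gamma$. Then $|x-y|\ge|y-y_0|/2$ for all $y\in\Gamma$. By \eqref{eq:pt},
\[
|v_{y_0}(x)|\les\omega,\qquad\sum_{y\ne y_0}|v_y(x)|\les\omega\sum_{j\in\Z^d\setminus\{0\}}(\vartheta/|j|)^n\les\omega\vartheta^n .
\]
Comparing both terms of $D(x)$ with $F(v_{y_0}(x))$ gives $|D(x)|\les\omega^{2k+1}\vartheta^n$. Therefore
\[
\norm D_{L^2(\T_L^d)}\les L^{d/2}(L\vartheta)^{-\ka-d/2}\vartheta^{\ka+d}=L^{-\ka}\vartheta^{d/2}\les L^{-\ka}.\qedhere
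\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section and the next, constants may also depend on $\phi$ and $T$. Let $g_r(s)=e^{-is\De}U_r(s)$ and $\psi_r=g_r(+\infty)$, so that $\psi_0=\phi_+$. Define
\[
g(t)=g_r(t-t_r)\quad(t\in I_r),\qquad w=\Pi_Lg,\qquad\eta=L^{2-\ka}/\La_L .
\]
The profile $f=e^{-it\De}u$ solves $i\partial_tf=\la\Nl_t^L(f)$, with $f(0)=w(0)$. The claim \eqref{eq:main} is that $\norm{f(t)-w(t)}_{L^2}\les\eta$ on $[0,Tt_*]$.

We first bound $g$. By Lemma \ref{lem:scat}, all $\psi_r$ have the $H^1$ norm of $\phi_+$, which is $O(1)$. Hence the constant in \eqref{eq:persist} is the same at every step, and the step at $r$ multiplies the $\Sigma^m$ norm by at most $1+C\ep_r$. By \eqref{eq:count} and \eqref{eq:per}, for every $m$,
\begin{equation}\label{eq:gbound}
\sup_{r\in\Far_L^T}\sup_{s\in\R}\norm{g_r(s)}_m+\sup_{t\le Tt_*}\norm{w(t)}_{m,L}\les1 .
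\end{equation}

Next, we show that $w$ is an approximate solution. In the interior of $I_r$ we have $i\partial_tw=\la q^{-\ka}\Pi_L\Nl_s(g)$. Thus Lemma \ref{lem:cons} gives
\[
\norm{i\partial_tw-\la\Nl_t^L(w)}_{L^2}\les\la L^{-\ka}.
\]
At the common endpoint of consecutive intervals $I_r$ and $I_{\tilde r}$, the function $w$ jumps. Since $g_r(+\infty)=g_{\tilde r}(-\infty)$, the estimates \eqref{eq:tail}, \eqref{eq:arc} and \eqref{eq:per} bound the $L^2$ norm of the jump by a constant times
\[
\ep_r(L/q)^{1-\ka}+\ep_{\tilde r}(L/\tilde q)^{1-\ka}=\la L^{-\ka}(L/q+L/\tilde q)\les\la L^{-\ka}(|I_r|+|I_{\tilde r}|).
\]
The intervals $I_r$, $r\in\Far_L^T$, have total length at most $Tt_*+2\pi L$. We conclude that
\begin{equation}\label{eq:approx}
\sup_{t\le Tt_*}\Big\|w(t)-w(0)+i\la\int_0^t\Nl_{t'}^L(w(t'))\,dt'\Big\|_{L^2}\les\la L^{-\ka}(t_*+L)\les\eta .
\end{equation}

We now use a continuity argument. Take $m=m_*$, and let $B\ge1$ be a constant such that $\norm{w(t)}_{m',L}\le B-1$ on $[0,Tt_*]$. For fixed $L$, the norm $\norm\cdot_{m,L}$ is equivalent to the $H^m$ norm. So a smooth solution exists near $t=0$, and it continues as long as $\norm f_{m,L}$ stays bounded. Suppose that $\norm{f(t)}_{m',L}\le B$ on an interval $[0,t_1)\subset[0,Tt_*]$. By \eqref{eq:tame}, \eqref{eq:count} and Gronwall's inequality,
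\begin{equation}\label{eq:fbound}
\sup_{t<t_1}\norm{f(t)}_{m,L}\les1 .
\end{equation}
By \eqref{eq:approx} and \eqref{eq:diff}, for $t<t_1$,
\[
\norm{f(t)-w(t)}_{L^2}\les\eta+\la\int_0^t\omega(t')^{2k}\norm{f(t')-w(t')}_{L^2}\,dt'.
\]
Using \eqref{eq:count} again, we obtain $\norm{f(t)-w(t)}_{L^2}\les\eta$. Interpolating with \eqref{eq:gbound} and \eqref{eq:fbound} by means of \eqref{eq:interp} gives
\[
\norm{f(t)-w(t)}_{m',L}\les\eta^{1-m'/m}.
\]
As $\eta\to0$ for $L\to\infty$, this is at most $1/2$ if $L\ge L_0$. Hence $\norm{f(t)}_{m',L}\le B-1/2$ on $[0,t_1)$. It follows that the solution exists on $[0,Tt_*]$ and satisfies \eqref{eq:main}.

Finally, \eqref{eq:tame} and induction extend \eqref{eq:fbound} to every $m$. Then \eqref{eq:interp} gives the convergence in all higher norms. This proves Theorem \ref{thm:main}.\qed

\section{Proof of Theorems \ref{thm:jump} and \ref{thm:CR}}\label{sec:lim}

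We keep the notation of Section \ref{sec:main} and fix $m\ge m_*$.

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Let $0\le\tau\le T$. At most $qT$ fractions in $(0,T]$ have denominator $q$, and $\sum_qq^{1-\ka}<\infty$. As in the proof of \eqref{eq:gbound}, $\norm{G_Q(\tau)}_m\les1$ uniformly in $Q$ and $\tau$.

Let $Q<\tilde Q$, and follow $\norm{G_Q-G_{\tilde Q}}_m$ through the fractions in $\Far_{\tilde Q}$. At a fraction with $q\le Q$, it is multiplied by at most $\exp(Cq^{-\ka})$, by \eqref{eq:lip}. At a fraction with $q>Q$, it increases by at most $Cq^{-\ka}$, by \eqref{eq:persist}. Therefore
\[
\sup_{\tau\le T}\norm{G_Q(\tau)-G_{\tilde Q}(\tau)}_m\les\sum_{q>Q}q^{1-\ka}\les Q^{2-\ka}.
\]
So $G$ exists. Being a locally uniform limit of step functions, it has one-sided limits. The relation \eqref{eq:jump} holds for $G_Q$ when $Q\ge q$, and it passes to the limit by \eqref{eq:lip}.

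Let $\tau$ be irrational, $t=\pi L^2\tau$, and let $r=a/q$ be the fraction with $t\in I_r$. Since $|\tau-r|\le1/L$, we have $q\to\infty$ as $L\to\infty$. Now $G_L(\tau)$ is either $g_r(-\infty)$ or $g_r(+\infty)$. Hence $\norm{g(t)-G_L(\tau)}_m\les q^{-\ka}$, and $g(t)\to G(\tau)$ in $\Sigma^m$. Since $t_*\sim L^2$, Theorem \ref{thm:main} and \eqref{eq:per} give \eqref{eq:irr}.

Finally, let $\phi\ne0$. The functions $G(r-)$, $r\le T$, are bounded in $\Sigma^{m+1}$ and have the $L^2$ norm of $\phi$. They lie in a compact subset of $\Sigma^m\setminus\{0\}$, on which $\Ham$ is bounded below by a positive constant. Since $\Ham(\psi)\le\norm{\Res(\psi)}_{L^2}\norm\psi_{L^2}$, we get $\norm{\Res(G(r-))}_{L^2}\sim1$. The last assertion now follows from \eqref{eq:jump} and \eqref{eq:born}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CR}]
Put $\delta=(\la/\La_L)^{1/2}$ and
\[
\mu(\tau)=\sum_{r\in\Far_L,\ 0<r\le\tau}\ep_r .
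\]
We first show that $\mu$ is nearly linear and has small jumps. By M\"obius inversion, the number of $1\le a\le q\tau$ coprime to $q$ differs from $\tau\varphi(q)$ by at most the number of divisors of $q$, which is $O(q^{1/2})$. Both quantities are also at most $q\tau$. Their difference is therefore $O(\tau^{1/2}q^{3/4})$. For $\tau\le2T/(\la\La_L)$ this gives
\begin{equation}\label{eq:mu}
|\mu(\tau)-\la\La_L\tau|\les\la\tau^{1/2}\sum_qq^{3/4-\ka}\les\delta .
\end{equation}
If $0<r\in\Far_L^T$, then $r\ge1/q$, and Lemma \ref{lem:count} yields
\begin{equation}\label{eq:small}
\ep_r\le\la q^{-1/2}\le\la r^{1/2}\les\delta .
\end{equation}

Let $r^-$ be the predecessor of $r>0$ in $\Far_L$. By \eqref{eq:born} and Taylor's formula for \eqref{eq:CR}, we have in $\Sigma^m$
\begin{align*}
\psi_r&=\psi_{r^-}-i\ep_r\Res(\psi_{r^-})+O(\ep_r^2),\\
h(\mu(r))&=h(\mu(r^-))-i\ep_r\Res\big(h(\mu(r^-))\big)+O(\ep_r^2).
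\end{align*}
Both sequences start at $\phi_+$ and stay bounded, and $\Res$ is Lipschitz on bounded sets. The discrete Gronwall inequality, \eqref{eq:count} and \eqref{eq:small} imply
\begin{equation}\label{eq:Euler}
\norm{\psi_r-h(\mu(r))}_m\les\sum_{0<\tilde r\le r}\ep_{\tilde r}^2\les\delta,\qquad r\in\Far_L^T .
\end{equation}

Now let $t\in I_r\cap[0,Tt_*]$ and $\tau=t/(\pi L^2)$, so that $t/t_*=\la\La_L\tau$. No element of $\Far_L$ lies strictly between $r$ and $\tau$. Hence \eqref{eq:mu} and \eqref{eq:small} give $|\mu(r)-t/t_*|\les\delta$. If $r>0$, then $\norm{g(t)-\psi_r}_m\les\ep_r\les\delta$. If $r=0$, then $\norm{g(t)-\psi_0}_m\les\la\jp t^{1-\ka}$ by \eqref{eq:tail}. Together with \eqref{eq:Euler},
\[
\norm{g(t)-h(t/t_*)}_m\les\delta+\la\jp t^{1-\ka}.
\]
Theorem \ref{thm:main} and \eqref{eq:per} now give \eqref{eq:CRbound}.
\end{proof}

\begin{rem}\label{rem:three}
Let $d=2$ and $k=1$. For integers $N$ and $M$, take $L=N$ and $\la=M^{-2}$. Then $v(t,x)=Nu(N^2M^2t,NMx)$ solves the cubic equation with coupling $1$ on $\T_1^2$. It has the same mass as $u$ and Fourier support in $M\Z^2$. In terms of the time variable of $v$, the slow time is
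\[
\sigma=\frac{\La_Nt}{\pi}=\Big(\frac6{\pi^3}+o(1)\Big)t\log N .
\]
The data in \cite[Theorem 1.5]{HK2} have Fourier coefficients $\alpha N^{-1}e^{-|n/N|^2}$ at the frequencies $Mn$, with $M=N^{10}$. They correspond to a Gaussian $\phi$ with $\norm\phi_{L^2}^2=2\pi^3\alpha^2$. Gaussians satisfy $\Res(\phi)=\frac14\norm\phi_{L^2}^2\phi$, see \cite{FGH}, and $\phi_+\to\phi$ since $\la\to0$. Theorem \ref{thm:CR} thus produces the factor $e^{-3i\alpha^2t\log N}$ found by Herr and Kwak, now for every amplitude $\alpha$.
\end{rem}

\section{Proof of Theorem \ref{thm:L2}}\label{sec:L2}

Let $d=2$, $k=1$ and $\la=1$. Then $\eta=1/\La_L$ and $\delta=\La_L^{-1/2}$ tend to zero. We start with the smooth case.

\begin{lem}\label{lem:smooth}
Theorem \ref{thm:L2} holds if $\phi\in\Sch(\R^2)$ and $u_L(0)=\Pi_L\phi$.
\end{lem}
\begin{proof}
The convergence \eqref{eq:L2conv} follows from Theorem \ref{thm:CR} and \eqref{eq:per}. For \eqref{eq:L4conv}, let $t=t_r+s\in I_r$. We apply in turn \eqref{eq:diff} with \eqref{eq:main}, Lemma \ref{lem:cons}, and \eqref{eq:per} with \eqref{eq:multi}:
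\begin{align*}
\norm{u_L(t)}_{L^4}^4=(\Nl_t^L(f),f)&=(\Nl_t^L(w),w)+O(\eta\omega^2)\\
&=q^{-2}(\Pi_L\Nl_s(g),\Pi_Lg)+O(\eta\omega^2+L^{-2})\\
&=\ep_r\norm{U_r(s)}_{L^4(\R^2)}^4+O(\eta\omega^2+L^{-2}).
\end{align*}
By \eqref{eq:count}, the error terms integrate to $O(\eta)$ over $[0,Tt_*]$.

In the main term we extend the $s$-integration to $\R$ if $r>0$, and to $[0,\infty)$ if $r=0$. Since $\norm{U_r(s)}_{L^4}^4\les\jp s^{-2}$, \eqref{eq:arc} shows that this costs $O(L^{-2}|I_r|)$ for each complete interval, and $O(\eta)$ in total. For large $L$, the last interval has $r>0$ and costs $O(\delta)$ by \eqref{eq:small}. For $r>0$, \eqref{eq:persist}, \eqref{eq:Euler} and the conservation of $\Ham$ give
\[
\norm{U_r}_{L^4(\R\times\R^2)}^4=\Ham(\psi_r)+O(\ep_r)=\Ham(\phi_+)+O(\delta).
\]
By \eqref{eq:mu} and \eqref{eq:small}, the sum of $\ep_r$ over $0<r\in\Far_L^T$ is $T+O(\delta)$. This proves \eqref{eq:L4conv}.
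\end{proof}

The passage to general data rests on the Strichartz estimate of Herr and Kwak. We write $\T^2=\T_1^2$.

\begin{prop}[{\cite[Theorem 1.2]{HK1}}]\label{prop:HK}
Let $S\subset\Z^2$ be a finite set with $\#S\ge2$, and let $f\in L^2(\T^2)$ have Fourier support in $S$. Then
\[
\norm{e^{it\De}f}_{L^4([0,1/\log\#S]\times\T^2)}\les\norm f_{L^2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
By Dodson's theorem \cite{Dod2} and the standard stability theory \cite{Tao}, the map $\phi\mapsto(U,\phi_+)$ is continuous from $L^2$ to $L^4([0,\infty)\times\R^2)\times L^2$. The Euclidean Strichartz estimate shows that $\Res$ is Lipschitz on bounded subsets of $L^2$. Since \eqref{eq:CR} conserves the mass, its flow is global and continuous on $L^2$. Thus $h$, uniformly on $[0,T]$, and the right-hand side of \eqref{eq:L4conv} depend continuously on $\phi\in L^2$.

Let $\beta>0$ be small, and choose $\tilde\phi\in\Sch$ with $\norm{\phi-\tilde\phi}_{L^2}\le\beta$. Let $\tilde u_L$ be the solution with initial value $\Pi_L\tilde\phi$. By Lemma \ref{lem:smooth} and the continuity just noted, it suffices to prove
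\begin{equation}\label{eq:stab}
\limsup_{L\to\infty}\norm{u_L-\tilde u_L}_{(L^\infty_tL^2_x\cap L^4_{t,x})([0,Tt_*]\times\T_L^2)}\le C\beta,
\end{equation}
with $C$ independent of $\beta$ and $\tilde\phi$.

Put $v(t,x)=Lu_L(L^2t,Lx)$, and define $\tilde v$ likewise. These functions solve the cubic equation on $\T^2$, where $H^1$ solutions are global \cite{Bou}. The rescaling preserves the norms in \eqref{eq:stab} and turns the time interval into $J=[0,\pi T/\La_L]$. By Lemma \ref{lem:smooth}, $\norm{\tilde v}_{L^4(J\times\T^2)}\le C_1$ for large $L$, where $C_1$ depends only on $\phi$ and $T$. Conservation of mass and energy gives
\[
\norm{v(t)}_{H^1}+\norm{\tilde v(t)}_{H^1}\les_\phi L^{A+1}
\]
for large $L$. Let $P$ be a smooth Littlewood--Paley projection to frequencies at most $K=L^{2A+4}$. By Sobolev embedding, $(1-P)v$ and $(1-P)\tilde v$ are $O(K^{-1/2}L^{A+1})=O(L^{-1})$ in $L^\infty_t(L^2_x\cap L^4_x)$.

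Fix a small absolute constant $c>0$. Since $|J|\les_{A,T}1/\log K$, we can divide $J$ into $O_{\phi,A,T}(1)$ intervals on which $\norm{\tilde v}_{L^4_{t,x}}\le c$, and which are short enough for Proposition \ref{prop:HK} to apply at frequencies $O(K)$. Let $I=[t_0,t_1]$ be contained in one of them. By duality and the Christ--Kiselev lemma \cite{CK}, the Duhamel operator composed with $P$ is uniformly bounded from $L^{4/3}_{t,x}$ to $L^\infty_tL^2_x\cap L^4_{t,x}$ on $I\times\T^2$. Hence the norm $Y$ of $v-\tilde v$ in the latter space satisfies
\[
Y\les\norm{v(t_0)-\tilde v(t_0)}_{L^2}+(c^2+Y^2)Y+o(1),\qquad L\to\infty .
\]
At time zero, $\limsup_L\norm{v(0)-\tilde v(0)}_{L^2}\le\beta$. For small $\beta$, a continuity argument on each of the intervals in turn yields \eqref{eq:stab}. This completes the proof.
\end{proof}

\end{document}
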